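# Escape from the droplet and fluctuations in critical planar β-ensembles

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the planar Coulomb gas at an arbitrary inverse temperature $\beta>0$, in a potential that is real analytic and strictly subharmonic near the droplet. The droplet may be disconnected and may have cusps and double points, and the effective potential may vanish outside it. We determine in total variation the joint law of the filling fractions and the outliers, and show that linear statistics are conditionally Gaussian. Phase transitions follow. An exterior critical point of order $k$ captures particles when $\beta<2-2/k$ and none when $\beta>2-2/k$. A critical curve captures a logarithmic number of particles when $\beta<2$ and none when $\beta>2$.

## 1. Introduction and statement of the results

### 1.1 Definitions and known results

For $V:\mathbb C\to\mathbb R$ and $\beta>0$, the planar $\beta$-ensemble is the probability measure
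$$
d\mathbb P_N\ \propto\ \prod_{i<j}|z_i-z_j|^\beta\prod_{i=1}^N e^{-\frac{N\beta}{2}V(z_i)}\,dz_i ,
$$
where $dz$ is area measure. Put $g=-\log|\cdot|$. For continuous confining $V$, the empirical measure converges to the equilibrium measure $\mu$, whose compact support $S$ is the *droplet*. For a suitable constant $C_V$, the effective potential
$$\zeta=g*\mu+V/2-C_V$$
is nonnegative and vanishes on $S$ [ST]. We call $V$ *critical* if $K=\{\zeta=0\}\setminus S$ is nonempty. The components of $K$ are called *outposts*.

Large deviations do not decide whether an outpost is occupied. On the real line, Fan, Guionnet, Song and Wang [FGSW] found that the answer depends on temperature: a nondegenerate critical point is occupied for $\beta<1$ and empty for $\beta>1$. Their proof uses the expansions of Borot and Guionnet [BG], which give the free energy through the constant term. For general $\beta$ in the plane, the expansions of [LS, BBNY, AS] have errors that are at least a power of $N$.

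At $\beta=2$ the planar model is determinantal. Gaussian fluctuations were proved in [RV, AHM]. Ameur, Charlier and Cronvall [ACC] treated radial potentials with outposts or disconnected droplets. Ameur and Cronvall [AC] extended this to certain level curves of the exterior conformal map, under a compatibility condition; see also [No, AJ].

For general $\beta$, the central limit theorem is due to Leblé and Serfaty [LS] and to Bauerschmidt, Bourgade, Nikula and Yau [BBNY]. For test functions that reach $\partial S$, the setting of [LS] has no outposts and no singular boundary points, and the test function must satisfy a flux condition on each component of $S$. Leblé and Serfaty suggest that singular points could be allowed, and expect a discrete Gaussian correction when the flux conditions fail.

We remove all three restrictions, for every $\beta$. Unlike [LS], we require analyticity near the droplet.

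**Assumption 1.**

- $V$ is continuous and $\liminf_{z\to\infty}V(z)/(2\log|z|)>1$.
- In a neighborhood of $S$, $V$ is real analytic and $\rho:=\Delta V/4\pi$ is positive.

Then $\mu=\rho\mathbf 1_S\,dz$ and $\zeta$ is continuous. As recalled in Section 2, $S$ has finitely many components $S_1,\dots,S_H$, and $K$ is compact. Any compact set outside the closed unit disk can occur as $K$: modify $V=|z|^2$ away from the disk so as to prescribe $\zeta$.

Fix small open neighborhoods $\mathbf A_h$ of the $S_h$ whose closures are disjoint and avoid $K$, and let $\mathbf A=\bigcup_h\mathbf A_h$. Fix a compact neighborhood $\mathbf B$ of $K$ disjoint from $\overline{\mathbf A}$. Let $n_h$ be the number of particles in $\mathbf A_h$, and put $q_h=n_h-N\mu(S_h)$. The particles $\eta_1,\dots,\eta_M$ outside $\mathbf A$ are the *outliers*.

For a smooth function $f$, let $f^S$ be the bounded continuous function equal to $f$ on $S$ and harmonic elsewhere. Put $\omega(\eta)=(\mathbf 1_{S_h}^S(\eta))_{h\le H}$. Let $G$ be the Green function of $\widehat{\mathbb C}\setminus S$, equal to zero between different components, and define $\gamma$ by $G(z,\eta)=g(z-\eta)+\gamma(\eta)+o(1)$ as $z\to\eta$. Finally, set
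$$
\kappa=\frac1\beta-\frac14,\qquad F(\nu)=\frac12\iint_{z\ne z'}g(z-z')\,d\nu\,d\nu,\qquad
\mathcal D(f)=\frac1{2\pi}\min_{c}\int|\nabla (f-c)^S|^2,
$$
where $c$ runs over the functions that are constant on each $S_h$, and
$$
\mathcal I(q,f)=\min\{F(\nu)+\nu(f):\ \nu\text{ a signed measure of finite energy on }S,\ \nu(S_h)=q_h\}.
$$
The minimizer is denoted by $\nu_{q,f}$. On the hyperplane $\sum y_h=0$, the function $\mathcal Q(y)=\mathcal I(y,\kappa\log\rho)$ is a strictly convex quadratic polynomial.

### 1.2 Main results

Let $c_\beta$ be the bulk free energy constant of Proposition B.1, which depends only on $\beta$. Define
$$
a_N(\eta)=N^{1-\beta/4}\exp\Big(\beta\big[c_\beta+\kappa(\log\rho)^S(\eta)-\tfrac12\gamma(\eta)-N\zeta(\eta)\big]\Big).
$$
On the set of $\mathbf n\in\mathbb Z^H$, $M\ge0$, $\eta\in\mathbf B^M$ with $M+\sum n_h=N$, let $\mathbb G_N$ be the probability measure proportional to
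$$
\frac{e^{-\beta\mathcal Q(y)}}{M!}\prod_{i<j}e^{-\beta G(\eta_i,\eta_j)}\prod_{j=1}^Ma_N(\eta_j)\,d\eta_j,
\qquad y=q+\sum_j\omega(\eta_j).\tag{1.1}
$$

**Theorem 1.1.** *Let $\beta>0$ and let Assumption 1 hold.*

1. *The total variation distance between the law of $(\mathbf n,\eta)$ and $\mathbb G_N$ tends to zero.*
2. *For every smooth $f$, the conditional law, given $(\mathbf n,\eta)$, of*
$$
\sum_{i=1}^Nf(z_i)-N\mu(f)-\sum_{j=1}^M(f-f^S)(\eta_j)-\nu_{y,\kappa\log\rho}(f)-\frac{\kappa}{2\pi}\int_S\Delta f
$$
*converges weakly, in probability, to the centered Gaussian law of variance $\mathcal D(f)/\beta$.*

Thus the outliers see the droplet as a conductor that releases particles at a fugacity of order $N^{1-\beta/4}$.

Suppose for a moment that $V$ is also real analytic near $K$, with $\Delta V>0$ there. By the analytic splitting lemma, near each point of $K$ there are coordinates in which $\zeta=x_2^2+x_1^{2k}$ or $\zeta=x_2^2$. We call $k\in\{1,2,\dots,\infty\}$ the *order* of the point. So $K$ consists of finitely many points of finite order and finitely many closed analytic curves.

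**Theorem 1.2.** *Let Assumption 1 hold and put $\Lambda_N=N^{1-\beta/4}\int_{\mathbf B}e^{-\beta N\zeta}$. The probability that there is an outlier tends to $0$ if and only if $\Lambda_N\to0$, and to $1$ if and only if $\Lambda_N\to\infty$.*

*Assume moreover that $K\ne\emptyset$ and that $V$ is real analytic with $\Delta V>0$ near $K$. Let $k$ be the largest order of a point of $K$.*

1. *This probability tends to $0$ if $\beta>2-2/k$ and to $1$ if $\beta<2-2/k$. It stays away from $0$ and $1$ if $\beta=2-2/k$.*
2. *Suppose $K$ is a single point, and let $\beta_j=2(k-1)/(k+2j)$ for $j\ge0$. If $\beta$ is none of the $\beta_j$, then $M=\#\{j:\beta_j>\beta\}$ with probability tending to one.*
3. *If $K$ contains a curve and $\beta<2$, then in probability*
$$
\frac{M}{\log N}\longrightarrow\frac{2-\beta}{4\beta}\operatorname{Cap}(K),
$$
*where $1/\operatorname{Cap}(K)$ is the minimum of $\iint G\,dp\,dp$ over probability measures $p$ on $K$.*

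**Corollary 1.3.** *Let Assumption 1 hold and suppose $\Lambda_N\to0$, as is the case when $K=\emptyset$. Then $\mathbf n$ is asymptotically a discrete Gaussian vector with weights $e^{-\beta\mathcal Q(q)}$. If $S$ is connected, possibly with cusps and double points, then for $f\in C_c^\infty$,*
$$
\sum_if(z_i)-N\mu(f)\ \Longrightarrow\ \mathcal N\Big(\frac\kappa{2\pi}\int\Delta f\,\big(\mathbf 1_S+(\log\rho)^S\big),\ \frac1{2\pi\beta}\int|\nabla f^S|^2\Big).
$$

**Remark 1.4.** Suppose only that $V$ is $C^2$ near $K$, with $\Delta V>0$. Locally, $K$ lies on a $C^1$ curve across which $\zeta$ grows quadratically. Integrating across it shows that $\Lambda_N\lesssim N^{1/2-\beta/4}$, and that $\Lambda_N=o(N^{1/2-\beta/4})$ exactly when $K$ has zero length. Hence there are no outliers for $\beta>2$. For $\beta=2$ there are none exactly when $K$ has zero length. Under Assumption 1, this confirms the expectation of [ACC, AC] that outposts of zero capacity are empty at $\beta=2$.

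**Remark 1.5.** The Ginibre partition function gives $e^{2c_2}=1/(\pi\sqrt2)$. Take $\beta=2$, $V$ radial, $S$ the unit disk and $K$ the circle of radius $R$. Then (1.1) gives
$$\mathbb P_N(M=1)/\mathbb P_N(M=0)\to\sqrt{\Delta V(1)/\Delta V(R)}\ R/(R^2-1),$$
in agreement with the Heine law of [ACC, AC].

### 1.3 Structure of the paper

Section 2 states the main estimate, Proposition 2.2, which determines ratios of partition functions up to a factor $1+o(1)$. Sections 3 and 4 deduce the theorems, and Section 5 proves the proposition. Its main step is that the partition function is almost log-convex in the number of particles, with defect close to $1/N$. This lets us take the discrete derivative of an expansion whose error is as large as $N^{1-c}$. The appendices contain the concentration estimates and that expansion.

### 1.4 Notation

We write $x\lesssim y$ for $|x|\le Cy$, and $x\approx y$ for a two-sided bound. We write $x\prec y$, or $x=O_\prec(y)$, for $|x|\le(\log N)^Cy$. Constants and exponents in a conclusion may depend on those in the hypotheses.

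The norm $\|f\|$ is the $C^{20}$ norm on a fixed disk containing $\overline{\mathbf A}$. Functions given near $\overline{\mathbf A}$ are extended by a fixed cutoff. A configuration $X$ is identified with $\sum\delta_{z_i}$, and an absolutely continuous measure with its density.

## 2. Preliminary and basic analysis

**The droplet.** Polarize $V$ to a holomorphic function $V(z,w)$. Since $\Delta V>0$, the equation $\partial_zV(z,w)=-2\partial(g*\mu)(z)$ can be solved for $w$ near any point of $\partial S$. The solution is continuous, is holomorphic on $\{\zeta>0\}$, and equals $\bar z$ on $\{\zeta=0\}$.

Sakai's theorem [Sa, Theorem 5.2] classifies the boundary points of a set with such a Schwarz function. Its isolated and degenerate cases are excluded at $p\in\partial S$, because $S$ has positive area near $p$. Therefore $\{\zeta=0\}=S$ near $p$, and $p$ is of one of three types:

- a *regular point*, where $S$ is one side of an analytic arc;
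- a *double point*, where $S$ lies between two distinct tangent analytic arcs;
- a *cusp*, where $S^c$ is the image of a half disk under a map $T$ that is holomorphic on the full disk and injective on the closed half disk, with $T-p$ having a double zero at the center.

There are finitely many singular points. The interior of $S$ has finitely many components, which we call *lobes*. The lobes of one $S_h$ are linked through double points. We use four consequences, for small $\delta$.

- **(G1)** The $\delta$-neighborhood of $\partial S$ has area $O(\delta)$.
- **(G2)** At distance at least $\delta$ from the singular points, $\partial S$ has a tubular neighborhood of width $\delta^C$, with normal coordinates whose derivatives are at most $\delta^{-C}$. Two points of a lobe at distance at least $\delta$ from $\partial S$ are joined by a path of bounded length that stays $\delta^C$ away from $\partial S$.
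- **(G3)** On $\mathbf A\setminus S$, the function $u=f-f^S$ satisfies $|D^ju|\lesssim\|f\|\,d_0^{1/2-j}$ for $j\le10$. Here $d_0$ is the distance to the singular points, capped at $1$. The same bound holds for $\zeta$.
- **(G4)** $\zeta\gtrsim\operatorname{dist}(\cdot,S)^C$ on $\mathbf A$.

The first two hold because the arcs have finite length and finite order of contact. For the others, cover $S^c$ near $\partial S$ by finitely many half-disk charts $T$. The functions $f^S\circ T$ and $(g*\mu)\circ T$ are harmonic, with smooth and analytic boundary values respectively. They are therefore smooth, respectively analytic, up to the diameter. This gives (G3), and the Łojasiewicz inequality for $\zeta\circ T$ gives (G4).

**The quadratic functional.** Let $\mathrm n$ be the outer normal of $S$. By (G3),
$$
\alpha_f:=\frac1{2\pi}\Delta f^S=\frac1{2\pi}\big(\mathbf 1_S\Delta f\,dz-\partial_{\mathrm n}u\,ds\big)
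$$
is a finite signed measure of mass zero, and $g*\alpha_f=f^S(\infty)-f^S$. The matrix $(\alpha_{\mathbf 1_{S_h}}(S_{h'}))$ is symmetric and negative semidefinite, and its kernel consists of the constant vectors.

The minimizer $\nu_{q,f}$ is characterized by $g*\nu+f$ being constant on each $S_h$. It is thus $\alpha_{f-c}$ plus a multiple of the Robin measure of $S$, for suitable $c$. Consequently
$$
\mathcal I(q,\xi+f)=\mathcal I(q,\xi)+\nu_{q,\xi}(f)-\tfrac12\mathcal D(f).\tag{2.1}
$$

**Partition functions.** For a background measure $\nu$, let
$$
Z_{\mathbf n}(\xi;\nu)=\frac1{\prod n_h!}\int_{\prod\mathbf A_h^{n_h}}e^{-\beta[F(\sigma)+\sigma(\xi)+NX(\zeta)]}\,dX,\qquad\sigma=X-\nu,
$$
and put $Z_{\mathbf n}(\xi)=Z_{\mathbf n}(\xi;N\mu)$. The background can be changed by the identity
$$
F(\sigma)+\sigma(\xi)=F(\sigma-\theta)+(\sigma-\theta)(\xi+g*\theta)+F(\theta)+\theta(\xi).\tag{2.2}
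$$
In each lobe $O$, fix a disk $B(z_O,6\ell)\subset O$ and a smooth radial probability density $b_O$ supported in $\{2\ell<|z-z_O|<3\ell\}$.

For a signed measure $\tau$, put
$$
\|\tau\|_*=\sup\Big\{|\tau(f)|:f\in C_c^\infty,\ \int|D^2f|\le1\Big\}.
$$
This norm is dilation invariant and is at most the total variation. By mollification it also controls continuous compactly supported $f$ whose Hessian is a finite measure.

Let $r_0=N^{-1/2}$. A measure $\tau$ supported in a fixed disk is *controlled* if $\|\tau\|_*\prec1$ and $\sup_z|\tau|(B(z,r_0))\prec1$. For $\tau=X-\nu$ with $\nu\lesssim N$, the first bound implies the second. A configuration is *good* if $X-\nu$ is controlled and $\max_{i\ne j}g(z_i-z_j)\prec1$. We write $X^\varepsilon$ for $X$ with each point spread over a circle of radius $\varepsilon$.

**Lemma 2.1.** *Let $\nu-N\mu$ be a combination of the $b_O$ with coefficients $o(N)$. Suppose $n_h-\nu(S_h)\prec1$ and $\|\xi\|\prec1$.*

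1. *Under the law defined by $Z_{\mathbf n}(\xi;\nu)$, with probability at least $1-e^{-\log^2N}$, the configuration is good, $\max_iN\zeta(z_i)\prec1$, and $\sup_S|g*(X^\varepsilon-\nu)|\prec1$ for a deterministic $\varepsilon\le e^{-\log^2N}$. The same holds under $\mathbb P_N$ with $\nu=N\mu$.*
2. *For some $c_1>0$,*
$$\log Z_{\mathbf n}(\xi;\nu)=\mathcal F(\nu)+O(N^{1-c_1}),\qquad \mathcal F(\nu):=-\beta\int\nu\,(\kappa\log\nu+c_\beta).$$

This is proved in the appendices. Our main estimate is the following.

**Proposition 2.2.** *There are constants $C_N$ such that, uniformly for $|q|+\|\xi\|\prec1$,*
$$
-\frac1\beta\log Z_{\mathbf n}(\xi)=C_N+\mathcal I\big(q,\xi+\kappa\log(N\rho)+c_\beta\big)+\frac\kappa{2\pi}\int_S\Delta\xi+o(1).
$$
*The total number $\sum n_h$ need not equal $N$.*

## 3. The law of the outliers and the fluctuations

We prove Theorem 1.1. The density of $\mathbb P_N$ is proportional to $e^{-\beta[F(X-N\mu)+NX(\zeta)]}$. So the law of $(\mathbf n,\eta)$ has density proportional to
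$$
\frac1{M!}Z_{\mathbf n}(\xi_\eta)\prod_{i<j}|\eta_i-\eta_j|^\beta\prod_je^{-\beta N\zeta(\eta_j)},\qquad\xi_\eta=\sum_jg(\cdot-\eta_j).\tag{3.1}
$$
By Lemma 2.1, for $C$ large, the event $\mathcal T=\{\eta\in\mathbf B^M,\ M+|q|\le(\log N)^C\}$ has probability tending to one. On $\mathcal T$, Proposition 2.2 applies. Since $\sum q_h=-M$, the constant $\kappa\log N+c_\beta$ contributes the factor $(N^{1-\beta/4}e^{\beta c_\beta})^M$.

Let $\omega_\eta$ be harmonic measure on $S$ seen from $\eta$. The neutral measure $\theta_j=\delta_{\eta_j}-\omega_{\eta_j}$ has potential $G(\cdot,\eta_j)-G(\infty,\eta_j)$. Hence it does not interact with neutral measures on $S$, its interaction with $\theta_i$ is $G(\eta_i,\eta_j)$, and $F(\theta_j)=\gamma(\eta_j)/2$. Substituting $\nu=\nu'-\sum\omega_{\eta_j}$ in the definition of $\mathcal I$ gives
$$
\sum_{i<j}g(\eta_i-\eta_j)+\mathcal I(q,\xi_\eta+\kappa\log\rho)
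=\sum_{i<j}G(\eta_i,\eta_j)+\sum_j\Big(\frac\gamma2-\kappa(\log\rho)^S\Big)(\eta_j)+\mathcal Q(y),
$$
with minimizer $\nu_*=\nu_{y,\kappa\log\rho}-\sum\omega_{\eta_j}$. Thus (3.1) and (1.1) are proportional on $\mathcal T$, up to a uniform factor $1+o(1)$.

It remains to check that $\mathbb G_N(\mathcal T)\to1$. For fixed $\eta$, the vector $y$ runs over a translate of a fixed lattice, so $\sum_{\mathbf n}e^{-\beta\mathcal Q(y)}\approx1$ uniformly, with Gaussian tails. The weight in (1.1) of having $M$ outliers is therefore
$$
W_M\approx\frac1{M!}\int_{\mathbf B^M}\prod_{i<j}e^{-\beta G(\eta_i,\eta_j)}\prod_ja_N(\eta_j)\,d\eta_j.\tag{3.2}
$$
We have $G\ge0$, and $\mathbf B$ splits into finitely many pieces on each of which $G\ge1$. Hence
$$
W_0\approx1,\qquad W_1\approx\Lambda_N,\qquad W_M\lesssim(C\Lambda_N)^Me^{-cM^2}.\tag{3.3}
$$
Since $\Lambda_N\lesssim N$, this proves the first assertion.

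For the second, let $\sigma$ be the counting measure of the particles in $\mathbf A$ minus $N\mu$. On $\mathcal T$, Proposition 2.2 and (2.1) give, for each real $s$,
$$
\log\mathbb E[e^{s\sigma(f)}\mid\mathbf n,\eta]=\log\frac{Z_{\mathbf n}(\xi_\eta-sf/\beta)}{Z_{\mathbf n}(\xi_\eta)}
=s\Big(\nu_*(f)+\frac\kappa{2\pi}\int_S\Delta f\Big)+\frac{s^2\mathcal D(f)}{2\beta}+o(1).
$$
Adding $\sum f(\eta_j)$ finishes the proof. ∎

## 4. Escaping particles

We prove Theorem 1.2. The criterion in terms of $\Lambda_N$ follows from (3.3). In the analytic case the normal form gives $\Lambda_N\approx N^{1/2-\beta/4-1/(2k)}$, which proves part 1.

By Lemma 2.1, from now on we may replace $\mathbf B$ in (3.2) by $\mathbf B_N=\mathbf B\cap\{N\zeta\le(\log N)^C\}$.

For part 2, the set $\mathbf B_N$ has diameter $O_\prec(N^{-1/2k})$, and $e^{-G(\eta,\eta')}\approx|\eta-\eta'|$ on it. Put
$$
\vartheta(M)=M\Big(\frac12-\frac\beta4-\frac1{2k}\Big)-\frac{\beta M(M-1)}{4k}.
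$$
Then $W_M\lesssim N^{\vartheta(M)}(\log N)^{CM^2}$ for all $M$. For fixed $M$, integration over $M$ boxes of size $N^{-1/2k}\times N^{-1/2}$, spaced $N^{-1/2k}$ apart, gives $W_M\gtrsim N^{\vartheta(M)}$. The increment $\vartheta(j+1)-\vartheta(j)$ has the sign of $\beta_j-\beta$. So $\vartheta$ has a unique maximizer, which carries all the mass in the limit.

For part 3, let $p_N$ be the probability measure on $\mathbf B_N$ proportional to $e^{-\beta N\zeta}$. By the normal form, $p_N(B(z,s))\lesssim s$, and $p_N$ converges to a measure $p$ with positive continuous density on the curves. We claim that, uniformly for $M\lesssim\log N$,
$$
\log\int\prod_{i<j}e^{-\beta G(\eta_i,\eta_j)}\,dp_N^{\otimes M}=-\frac{\beta M^2}{2\operatorname{Cap}(K)}+o(\log^2N).
$$

For the upper bound, replace $G$ by $\min(G,T)$ and restore the diagonal at a cost $O(TM)$. By compactness, the minimal truncated energy on $\mathbf B_N$ tends to $1/\operatorname{Cap}(K)$ as $N\to\infty$ and then $T\to\infty$.

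For the lower bound, apply Jensen's inequality with independent points of law proportional to $\phi\,p_N$, where $\phi>0$ is continuous. The bound on $p_N(B(z,s))$ makes $G$ uniformly integrable. Isolated points carry no equilibrium mass, so mollifying along the curves gives probability measures $\phi p$ with energy arbitrarily close to $1/\operatorname{Cap}(K)$. This proves the claim.

By (3.3), only $M\lesssim\log N$ contributes, and in that range
$$
\log W_M=\Big(\frac12-\frac\beta4\Big)M\log N-\frac{\beta M^2}{2\operatorname{Cap}(K)}+o(\log^2N).
$$
Maximizing in $M$ proves part 3. Corollary 1.3 is the case $M=0$ of Theorem 1.1. ∎

## 5. Proof of Proposition 2.2

Throughout this section $|q|+\|\xi\|\prec1$. Write $\tilde\xi=\xi+\kappa\log(N\rho)+c_\beta$ and
$$
\mathcal R(\mathbf n,\xi)=-\frac1\beta\log Z_{\mathbf n}(\xi)-\mathcal I(q,\tilde\xi)-\frac\kappa{2\pi}\int_S\Delta\xi .
$$
We call $\alpha_f(\overline O)$ the *flux* of $f$ through the lobe $O$. The function $f$ is *balanced* if all its fluxes vanish.

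**Proposition 5.1.** *If $f$ is balanced and $\|f\|\prec1$, then $\mathcal R(\mathbf n,\xi+f)=\mathcal R(\mathbf n,\xi)+O(N^{-c})$.*

**Proposition 5.2.** *If $O\subset S_h$ is a lobe, then $\mathcal R(\mathbf n+\mathbf e_h,\xi-g*b_O)=\mathcal R(\mathbf n,\xi)+O(N^{-c})$.*

We first deduce Proposition 2.2 from these. Let two different lobes $O,O'$ meet at a double point $p$, and fix $\epsilon>0$. For small $r$, choose points $w(r)\in O$ and $w'(r)\in O'$ at distance $r$ from $p$, continuously in $r$. Let $\phi$ be the difference of the images under $w$ and $w'$ of the probability measure $dr/(Lr)$ on $[e^{-L}r_1,r_1]$. Then
$$
F(\phi)\le\frac1{L^2}\iint\log\frac{r+r'}{|r-r'|}\,\frac{dr\,dr'}{rr'}\lesssim\frac1L .
$$
Take $L$ large and mollify $\phi$. The function $f_p=-g*\phi$ then has flux $1$ through $O$, flux $-1$ through $O'$, no other flux, and $\mathcal D(f_p)\le\epsilon$.

Put $R(s)=\mathcal R(\mathbf n,\xi+sf_p)$ for $s\prec1$. Apply Proposition 5.2 forwards in $O$ and backwards in $O'$, then Proposition 5.1 to the balanced function $f_p+g*(b_O-b_{O'})$. This gives $R(s+1)=R(s)+O(N^{-c})$.

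Moreover $R(s)-\epsilon s^2/2$ is concave, by (2.1) and the convexity of $\log Z$. On any unit interval, $R$ is therefore at least its value at an endpoint, minus $\epsilon/8+O(N^{-c})$. Using the intervals $[0,1]$ and $[s,s+1]$ for $0\le s\le 1$, and then periodicity, we get
$$
|R(s)-R(0)|\le\epsilon+o(1)\qquad\text{for }s\prec1.\tag{5.1}
$$

Now fix $\mathbf n^0$ with $|q^0_h|\le1$. Using Proposition 5.2 $O_\prec(1)$ times, we reduce to $\mathbf n=\mathbf n^0$. Adding to $\xi$ a function constant on each $\mathbf A_h$ does not change $\mathcal R$, so we may assume $\alpha_\xi(S_h)=0$ for all $h$. Then $\xi$ is a balanced function plus a combination of the $f_p$ with coefficients $O_\prec(1)$. By (5.1) and Proposition 5.1,
$$|\mathcal R(\mathbf n,\xi)-\mathcal R(\mathbf n^0,0)|\le C\epsilon+o(1).$$
Since $\epsilon$ is arbitrary, Proposition 2.2 follows with $C_N=\mathcal R(\mathbf n^0,0)$. ∎

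### 5.1 Proof of Proposition 5.1

By (2.1) and linearity, it suffices to show that for balanced $f$ with $\|f\|\le1$,
$$
\mathbb E\,\sigma(f)=\nu_{q,\tilde\xi}(f)+\frac\kappa{2\pi}\int_S\Delta f+O(N^{-c}).\tag{5.2}
$$
Here $\mathbb E$ refers to the law defined by $Z_{\mathbf n}(\xi)$, and $\sigma=X-N\mu$. The observables below are bounded by powers of $N$, so we may ignore the exceptional event of Lemma 2.1.

We use the loop equation, as in [AHM, BBNY]. It may have no smooth solution at singular points, so we solve it approximately. Let $u=f-f^S$. Let $\chi$ be a cutoff equal to $0$ within distance $\delta$ of the singular points and to $1$ beyond distance $2\delta$.

**Lemma 5.3.** *There is a vector field $\psi$, compactly supported in $\mathbf A$, such that:*

- *$\|\psi\|_{C^5}\le\delta^{-C}$;*
- *$2\pi\rho\,\psi\cdot\mathrm n=\chi\,\partial_{\mathrm n}u$ on $\partial S$, and $\psi=0$ on $S^c$ within $\delta/2$ of the singular points;*
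- *$\operatorname{div}(\psi\mu)=\alpha_f+e$, where $|e|(\mathbb C)\lesssim\delta^{1/2}$ and $|e|(B(z,s))\le\delta^{-C}s^{1/2}$.*

*Proof.* Using (G2) and (G3), extend $\chi\,\partial_{\mathrm n}u\,\mathrm n/(2\pi\rho)$ to a field $\psi_1$ supported in the tubular neighborhood. The boundary part of $\operatorname{div}(\psi_1\mu)-\alpha_f$ is $(1-\chi)\partial_{\mathrm n}u\,ds/2\pi$, which obeys the bounds required of $e$.

As $f$ is balanced, the function $w=\Delta f/2\pi-\operatorname{div}(\rho\psi_1)$ has integral $O(\delta^{1/2})$ on each lobe. Cut $w$ off within distance $\delta^{C'}$ of $\partial S$. By (G1), this changes it by $O(\delta)$ in $L^1$ if $C'$ is large. Then subtract multiples of the $b_O$ to make its integral on each lobe zero.

It remains to write the result as $\operatorname{div}(\rho\psi_2)$ with $\psi_2$ compactly supported in the lobes. Use a partition of unity whose scale is a high power of $\delta$. Each piece equals a multiple of a standard bump plus the divergence of a field supported at the same scale. Moving the bumps to one point of the lobe along the paths of (G2) changes them by divergences, and there they cancel. All bounds are polynomial in $1/\delta$. Take $\psi=\psi_1+\psi_2$. ∎

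In complex notation, put $[\psi](z,z')=(\psi(z)-\psi(z'))/(z-z')$ and
$$\mathcal A_\psi=-\tfrac12\iint_{z\neq z'}\operatorname{Re}[\psi]\,d\sigma\,d\sigma.$$
The next proof follows the comparison idea of [LS].

**Lemma 5.4.** $\mathbb E\mathcal A_\psi=\frac N4\mu(\operatorname{div}\psi)+O_\prec(N^{1-c_1/2}\|\psi\|_{C^5})$.

*Proof.* Normalize $\|\psi\|_{C^5}=1$. By (2.2), we may replace $N\mu$ by a background $\nu$ of mass $\sum n_h$ that differs from it by $O_\prec(1)$ multiples of the $b_O$. By Lemma A.2, this changes $\mathcal A_\psi$ by $O_\prec(1)$.

Let $\Phi=\mathrm{id}+s\psi$ with $s=\pm N^{-c_1/2}$. On good configurations, Lemma A.2 with $r=1$ gives
$$F(\Phi_\#\sigma)=F(\sigma)+s\mathcal A_\psi+O_\prec(s^2N).$$
Up to the same error, the logarithm of the Jacobian of $X\mapsto\Phi(X)$ is $sN\mu(\operatorname{div}\psi)$, and $\mathcal F(\Phi_\#\nu)-\mathcal F(\nu)=(1-\beta/4)sN\mu(\operatorname{div}\psi)$.

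The map $\Phi$ preserves goodness. Changing variables, and using Proposition B.1 for $\Phi_\#\nu$ and Lemma 2.1 for $\nu$, we obtain
$$
\mathbb E\Big[\mathbf 1_{\rm good}\exp\Big(-\beta s\big(\mathcal A_\psi-\tfrac N4\mu(\operatorname{div}\psi)\big)\Big)\Big]\le\exp O_\prec(N^{1-c_1}).
$$
Apply Jensen's inequality with both signs of $s$. ∎

Take $\psi$ from Lemma 5.3 and put $\Xi\psi=\psi\cdot\nabla\zeta-g*\operatorname{div}(\psi\mu)$. Integration by parts gives the loop equation
$$
\mathbb E\big[N\sigma(\Xi\psi)+\mathcal A_\psi+X(\psi\cdot\nabla\xi)-\beta^{-1}X(\operatorname{div}\psi)\big]=0.
$$
By Lemma 5.4,
$$
\mathbb E\,\sigma(\Xi\psi)=\kappa\mu(\operatorname{div}\psi)-\mu(\psi\cdot\nabla\xi)+O(\delta^{-C}N^{-c}).
$$
Write $\rho\operatorname{div}\psi=\operatorname{div}(\rho\psi)-\rho\,\psi\cdot\nabla\log\rho$. By Lemma 5.3, the main term equals
$$
\alpha_f(\xi+\kappa\log\rho)+\frac\kappa{2\pi}\int_S\Delta f+O_\prec(\delta^{1/2}).
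$$

Next,
$$
f-f^S(\infty)-\Xi\psi=g*e+(1-\chi)u+v,\qquad v=\chi u-\psi\cdot\nabla\zeta .
$$
We bound the three terms on the right.

- The bound on $g*(X^\varepsilon-N\mu)$ gives $\sigma(g*e)\prec\delta^{1/2}$. The error from spreading the points is $O(N\delta^{-C}\varepsilon^{1/2})$, which is negligible.
- By (G3), the Hessian of $(1-\chi)u$, including its part on $\partial S$, has mass $O(\delta^{1/2})$. So $\sigma((1-\chi)u)\prec\delta^{1/2}$.
- At regular boundary points $\nabla\zeta=0$, and the exterior Hessian of $\zeta$ is $2\pi\rho\,\mathrm n\otimes\mathrm n$. Hence $v$ and its gradient vanish on $\partial S$, and $|v|\le\delta^{-C}\operatorname{dist}(\cdot,S)^2$. By (G4), all particles are within $N^{-c}$ of $S$. By (G1) and $\|\sigma\|_*\prec1$, only $O_\prec(1/s)$ particles are at distance at least $s$ from $S$. Summing over dyadic $s$ gives $\sigma(v)\prec\delta^{-C}N^{-c}$.

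Choose $\delta$ to be a small negative power of $N$. Finally, $g*\nu_{q,\tilde\xi}+\tilde\xi$ is constant on each $S_h$ and $\alpha_f(S_h)=0$, so
$$\nu_{q,\tilde\xi}(f)=f^S(\infty)\sum q_h+\alpha_f(\xi+\kappa\log\rho).$$
This proves (5.2). ∎

### 5.2 Proof of Proposition 5.2

Write $b=b_O$. For $|m|\le 2N^{1-c_1/2}$, put
$$\nu_m=N\mu+mb,\qquad Z_m=Z_{\mathbf n+m\mathbf e_h}(\xi;\nu_m).$$
Let $\pi_m$ be the corresponding unnormalized measure, of mass $Z_m$. Fix a small $a>0$, and set $r=N^{-1/2+a}$ and $\tau_N=N^{-1+(3+3\beta)a}$.

**Lemma 5.5.** $Z_{m+1}Z_{m-1}\ge(1-C\tau_N)Z_m^2$.

Assume this for now. The sequence $\log Z_m-\mathcal F(\nu_m)$ is $O(N^{1-c_1})$, and its second differences are at least $-C\tau_N$. Compare its increment at $0$ with its average increments over $N^{1-c_1/2}$ steps to the left and to the right. That increment is then $O(N^{-c_1/2}+N^{1-c_1/2}\tau_N)$. For small $a$ we conclude that
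$$
-\frac1\beta\log\frac{Z_1}{Z_0}=\kappa\,b(\log N\rho)+\kappa+c_\beta+O(N^{-c}).
$$
By (2.2), this says
$$
-\frac1\beta\log\frac{Z_{\mathbf n+\mathbf e_h}(\xi-g*b)}{Z_{\mathbf n}(\xi)}=b(\tilde\xi)-F(b)+\kappa+O(N^{-c}).
$$
On the other hand, $\mathcal I(q+\mathbf e_h,\tilde\xi-g*b)=\mathcal I(q,\tilde\xi)+b(\tilde\xi)-F(b)$ and $\int_S\Delta(-g*b)=2\pi$. This proves Proposition 5.2.

It remains to prove Lemma 5.5. Ginibre [Gi] proved an inequality of this kind for short-range systems. Our proof uses particle insertion [W] with truncated weights, as in [Be]. A bare insertion changes the Coulomb potential everywhere, so we combine it with a transport that screens the new charge.

**Screened insertion.** For $x\in B(z_O,\ell)$, let $b_x$ be a fixed smooth radial probability density rescaled to $B(x,r)$. Put $U_x=g*(\delta_x-b_x)$, which vanishes outside $B(x,r)$, and $d_x(z)=r+|z-x|$.

The field $-\nabla g*(b_x-b)/2\pi$ has divergence $b_x-b$. Outside $B(z_O,3\ell)$ it has a single-valued stream function. Cutting this function off gives a field $v_x$ with the same divergence, supported in $B(z_O,5\ell)$. On $B(z_O,2\ell)$ it depends only on $z-x$, and it vanishes at $x$.

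Let $\Phi=\Phi_{m,x}=\mathrm{id}+\varphi$ be the time-one flow of $v_x/(\nu_m+s(b-b_x))$, $0\le s\le1$. Then
$$
\Phi(x)=x,\qquad\Phi_\#\nu_m=\nu_{m+1}-b_x .
$$

Treat $m$ as a real parameter. Say that a family $f_{m,x}(z)$ has *order $\alpha$* if the $z$-derivatives of order $j\le6$ of each of
$$f,\qquad(\nabla_x+\nabla_z)f,\qquad N\partial_mf$$
are $O_\prec(N^{-1}d_x^{-\alpha-j})$. The velocity field obeys these bounds with $\alpha=1$ for every $j$, and its gradient is $O(N^{-2a})$. Differentiating the flow equation in the variable $z-x$ shows that $\Phi^{\pm1}-\mathrm{id}$ have order $1$. It also shows that
$$f=\xi\circ\Phi-\xi-\beta^{-1}\log\det D\Phi$$
and $f\circ\Phi^{-1}$ have order $2$.

For a configuration $Y$ at level $m$, put $\sigma_Y=Y-\nu_m$ and $Y^x=\Phi(Y)\cup\{x\}$. Then
$$\sigma_{Y^x}=\Phi_\#\sigma_Y+\delta_x-b_x.$$
The inverse operation is written $X\mapsto X_x$, for $x\in X$. Both operations preserve goodness, with larger constants, provided the new point is at distance at least $N^{-2}$ from $Y$. Indeed, $\Phi^{\pm1}$ act boundedly for $\|\cdot\|_*$, because $\|D^2\Phi^{\pm1}\|_{L^2}\lesssim1$ and $\|\nabla w\|_{L^2}\lesssim\|D^2w\|_{L^1}$ for test functions $w$.

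Let $E(x,Y)$ be the change of $F(\sigma)+\sigma(\xi)$ under the insertion, minus $\beta^{-1}Y(\log\det D\Phi)$. A change of variables gives, for any $\phi\ge0$,
$$
\int\pi_m(dY)\int dx\,e^{-\beta E(x,Y)}\phi(x,Y)=\int\pi_{m+1}(dX)\sum_{x\in X}\phi(x,X_x).\tag{5.3}
$$
Put $E^+(x,Y)=E(x,Y)$ and $E^-(x,X)=E(x,X_x)$. Expanding the energy,
$$
E^+=\tfrac12\iint_{z\ne z'}J\,d\sigma_Y\,d\sigma_Y+\sigma_Y(U_x\circ\Phi)+\sigma_Y(f)+c_m(x),\qquad J=-\log|1+[\varphi]|,\tag{5.4}
$$
where
$$
c_m(x)=F(\delta_x-b_x)+(\delta_x-b_x)(\xi)-\frac1\beta\int\big(\nu_m\log\nu_m-(\nu_{m+1}-b_x)\log(\nu_{m+1}-b_x)\big).
$$
Thus $|c_m|+|\nabla_xc_m|+N|\partial_mc_m|\prec1$. Similarly, with $\bar\sigma_X=\sigma_X-\delta_x+b_x$,
$$
E^-=\tfrac12\iint_{z\ne z'}\log|[\Phi^{-1}]|\,d\bar\sigma_X\,d\bar\sigma_X+\bar\sigma_X(U_x)+\bar\sigma_X(f\circ\Phi^{-1})+c_m(x).\tag{5.5}
$$
By Lemma A.2, on good configurations $E^-\prec1$ and $E^+\ge-O_\prec(1)$. For the terms containing $U_x$, we treat $B(x,r_0)$ separately, using the separation of the particles and the sign of the singularity.

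**Lemma 5.6.** *Let $Y$ and $X=Y^y$ be good. Put $\Psi=\Phi_{m,y}$ and $R=r+|x-y|$. For $x,y\in B(z_O,3\ell/4)$, with $x\notin Y\cup\{y\}$ for the sign $+$ and $x\in Y$ for the sign $-$,*
$$
|E^\pm(\Psi(x),X)-E^\pm(x,Y)|\le O_\prec\Big(\frac1{NR^2}\Big)+\mathbf 1_{|x-y|\le4r}\Big(C+\Big|\log\frac r{|x-y|}\Big|\Big).
$$

*Proof.* Put $\epsilon=1/(NR^2)$, $\psi=\Psi-\mathrm{id}$, $x'=\Psi(x)$ and $d=\min(d_x,d_y)$. Note that $d_xd_y\gtrsim Rd$. Primes denote objects at $(m+1,x')$.

For a family $w$ of order $\alpha\ge1$, let $\tilde w=w'\circ\Psi$. We claim that
$$
|D^j(\tilde w-w)|\prec\epsilon N^{-1}d^{-\alpha-j},\qquad j\le4.\tag{5.6}
$$
The $s$-derivative of $w_{m+s,\,x+s\psi(x)}(z+s\psi(z))$ is
$$
\partial_mw+\psi(x)\cdot(\nabla_x+\nabla_z)w+(\psi(z)-\psi(x))\cdot\nabla_zw .
$$
The claim follows from the bounds
$$|\psi(x)|\prec\frac1{NR},\qquad|\psi(z)-\psi(x)|\prec \frac{d_x}{NRd_y},\qquad|D^i\psi|\prec \frac1{Nd_y^{1+i}}.$$

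Consider $E^+$. We have $\sigma_X=\Psi_\#\sigma_Y+e$, with $e=\delta_y-b_y$. We compare the terms of (5.4) one by one.

*The quadratic term without $e$.* Direct computation gives
$$
J'(\Psi z,\Psi z')-J(z,z')=-\log\Big|1+\frac{[\tilde\varphi-\varphi]-[\varphi][\psi]}{(1+[\varphi])(1+[\psi])}\Big|.
$$
By (5.6) and $d_xd_y\gtrsim Rd$, this is $\epsilon$ times an admissible kernel in the sense of Lemma A.2. It contributes $O_\prec(\epsilon)$.

*The quadratic term with $e$.* This is $\frac12\iint J'(z,z')\,de(z)\,d\tau(z')$, where $\tau=2\sigma_X-e$ is controlled. Let $\chi$ be a cutoff equal to $1$ on $B(y,2r)$ and supported in $B(y,4r)$. For $z\in B(y,r)$, consider the two functions of $z'$
$$
\chi(z')J'(z,z'),\qquad(1-\chi(z'))\big(J'(z,z')-J'(y,z')\big).
$$
The first has $j$-th derivatives $O_\prec(\epsilon|z'-z|^{-j})$. By the mean value theorem in $z$, the second has $j$-th derivatives
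$$
\prec\frac r{\min(|z'-y|,R)}\cdot\frac{d(z')^{-j}}{NR\,d_x(z')}\lesssim\epsilon\,d(z')^{-j}.
$$
Since $e$ has mass zero, Lemma A.2 bounds this term by $O_\prec(\epsilon)$.

*The term with $U$.* We have $\Phi'\Psi(z)-x'=\Phi(z)-x+\theta(z)$, where $\theta=\tilde\varphi-\varphi+\psi-\psi(x)$. Here $\theta(x)=0$, and $|D^j\theta|\prec\epsilon r^{1-j}$ on $B(x,2r)$ for $j=1,2$. So $U_{x'}\circ\Phi'\circ\Psi-U_x\circ\Phi$ has $j$-th derivatives $O_\prec(\epsilon|z-x|^{-j})$, and its $\sigma_Y$-integral is $O_\prec(\epsilon)$. The remainder $e(U_{x'}\circ\Phi')$ vanishes for $|x-y|>4r$. Otherwise it gives the last term in the lemma.

*The other terms.* We have $\sigma_Y(\tilde f-f)\prec\epsilon$ by (5.6). Also $e(f')\prec\epsilon$ and $c_{m+1}(x')-c_m(x)\prec\epsilon$.

For $E^-$, use (5.5) in the same way. The only change is that $\bar\sigma_X=\Psi_\#\bar\sigma_Y+e+e'$, with $e'=b_{x'}-\Psi_\#b_x$. This measure has density $O_\prec(\epsilon r^{-2})$ on $B(x',2r)$. So $e'/\epsilon$ is controlled, and $e'$ contributes $O_\prec(\epsilon)$. ∎

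**Lemma 5.7.** *Let $X$ be good and let $y\in X\cap B(z_O,\ell/2)$. The set of $x\in B(y,2r_0)$ with $E^+(x,X)\le E^-(y,X)+3a\log N$ has area at least $N^{-1}(\log N)^{-C}$.*

*Proof.* Let $Y=X_y$ and $P(x)=\sigma_Y(U_x)$. In (5.4), the kernel $r\nabla_xJ$ is admissible. The terms $\sigma_Y(f)$ and $\sigma_Y(U_x\circ\Phi-U_x)$ are $O_\prec(N^{-2a})$. Hence, on $B(y,r_0)$,
$$E(x,Y)-E(y,Y)=P(x)-P(y)+o(1).$$
Now $\Delta P=2\pi(\sigma_Y(b_x)-\sigma_Y)\le CN$, so the mean of $P$ on this disk is at most $P(y)+C$. Also $P-P(y)\ge-O_\prec(1)$. By Markov's inequality, $P\le P(y)+C+1$ on a fraction $(\log N)^{-C}$ of the disk. Discard $B(y,r_0N^{-a})$ and apply Lemma 5.6, which costs at most $2a\log N+C$. ∎

*Proof of Lemma 5.5.* Fix a smooth nonzero $\lambda$, supported in $B(z_O,\ell/2)$, with $0\le\lambda\le1$. For good $X$ we have $X(\lambda)\approx N$. Define
$$
\bar E(X)=\frac1{X(\lambda)}\sum_{x\in X}\lambda(x)E^-(x,X),
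$$
$$
I^-(X)=\frac1N\sum_{x\in X}\lambda(x)\min\big(1,e^{\beta(E^-(x,X)-\bar E(X))}\big),\qquad
I^+(X)=\int\lambda(x)\min\big(1,e^{-\beta(E^+(x,X)-\bar E(X))}\big)dx .
$$
Since $E^-\prec1$, each of the sets $\{E^-\ge\bar E-1\}$ and $\{E^-\le\bar E+1\}$ carries $\lambda$-weight at least $N(\log N)^{-C}$. The first set gives $I^-\ge(\log N)^{-C}$. The second, together with Lemma 5.7, gives $I^+\ge N^{-3a\beta}(\log N)^{-C}$, because each point lies in $O_\prec(1)$ of the disks $B(y,2r_0)$.

Sum and integrate the bound of Lemma 5.6 over $x$. We also use $|\Psi(x)-x|\prec1/(NR)$ and $|\det D\Psi(x)-1|\prec1/(NR^2)$. It follows that $\bar E$, $I^-$ and $I^+$ each change by $O_\prec(r^2)$ under one insertion between good configurations. So $e^{\beta\bar E}$, $I^-$ and $I^+$ change by factors $1+O(\tau_N)$.

Put $T=e^{-\beta\bar E}I^+/(NI^-)$. Apply (5.3) with
$$
\phi=\mathbf 1\{Y\text{ good},\ \operatorname{dist}(x,Y)\ge N^{-2}\}\ \frac{\lambda(x)\min(1,e^{\beta(E(x,Y)-\bar E(Y^x))})}{NI^-(Y^x)} .
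$$
The sum on the right of (5.3) is at most $1$. Therefore
$$Z_{m+1}\ge(1-C\tau_N)\int_{\rm good}T\,d\pi_m.$$
Next apply (5.3) at level $m-1$ with
$$
\phi=\mathbf 1\{Y^x\text{ good}\}\ \frac{\lambda(x)\min(e^{\beta E(x,Y)},e^{\beta\bar E(Y)})}{I^+(Y)} .
$$
Now the $x$-integral on the left is at most $1$. Therefore
$$Z_{m-1}\ge(1-C\tau_N)\int_{\rm good}T^{-1}d\pi_m.$$
Multiply the two bounds, and use the Cauchy–Schwarz inequality and Lemma 2.1. ∎

## Appendix A. Concentration lemmas

### A.1 The electric potential

The first step of the next proof is the Lagrange polynomial argument of [A]. For related bounds, see [LLZ, Th].

**Lemma A.1.** *Fix $b>0$. Let $\nu\ge0$ have mass $n$ and density at most $n^b$. Let $U\subset B(0,n^b)$ contain the $n^{-b}$-neighborhood of $\operatorname{supp}\nu$. Let $W\ge-w$ on $U$, and $W\le w$ on that neighborhood. Give $U^n$ the law proportional to $e^{-\beta[F(X-\nu)+X(W)]}$.*

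*For $t\ge C(w+\log n)$ and $\varepsilon=e^{-t}$, with probability at least $1-e^{-ct}$,*
$$
\min_{i\ne j}|z_i-z_j|\ge e^{-t/2},\qquad\max_iW(z_i)\le t,\qquad\|g*(X^\varepsilon-\nu)\|_\infty+\|X-\nu\|_*\le Ct .
$$

*Proof.* Put $u=-g*(X-\nu)$ and $u_i=u-\log|\cdot-z_i|$. These functions are subharmonic off $\operatorname{supp}\nu$ and bounded above at infinity. Their maxima $M$ and $M_i$ are thus attained on $\operatorname{supp}\nu$, and $M\le M_i+C\log n$.

Given the other points, $z_i$ has density proportional to $e^{\beta(u_i-W)}$. The function $u_i$ is the log-modulus of a polynomial plus an $n^C$-Lipschitz function. By the submean inequality at its maximum, the normalizing integral is at least $n^{-C}e^{\beta(M_i-w)}$. So, with the stated probability,
$$u_i(z_i)-W(z_i)\ge M_i-t/4\qquad\text{for all }i.$$
This bounds $W(z_i)$.

If $|z_i-z_j|\le n^{-C}$, apply the maximum principle to the polynomial part of $u_i-\log|\cdot-z_j|$ on $B(z_j,n^{-C})$. It gives $\log|z_i-z_j|\ge-t/4-w-C\log n\ge-t/2$.

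On $B(z_i,\varepsilon)$, the function $u^\varepsilon=-g*(X^\varepsilon-\nu)$ equals $u_i-t$ and varies by at most $1$. So it lies in $[M-Ct,M+1]$ there. Outside these disks it equals $u$, which is superharmonic there and harmonic at infinity. The same bounds therefore hold everywhere. As $u^\varepsilon(\infty)=0$, we get $|u^\varepsilon|\le Ct$.

This gives $|(X^\varepsilon-\nu)(f)|\le Ct\|\Delta f\|_{L^1}$. Finally, the embedding $W^{2,1}\subset C^0$ on a disk, taken modulo affine functions, shows that $f(z_i)$ differs from its circle average by $O(\int_{B(z_i,\varepsilon)}|D^2f|)$. These disks are disjoint, so the bound on $\|X-\nu\|_*$ follows. ∎

*Proof of Lemma 2.1(1).* Under $\mathbb P_N$, the bound on the normalizing integral gives
$$\mathbb P_N(|z_i|>R)\le N^C\int_{|z|>R}e^{-\beta N\zeta}.$$
This is exponentially small for a large fixed $R$. Apply Lemma A.1 with $U=B(0,R)$ and $W=N\zeta$.

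For the constrained law, use (2.2) to arrange $\nu(S_h)=n_h$. First drop the constraints, and take $U=\mathbf A$ and $W=N\zeta+\xi$. With probability at least $1/2$, Lemma A.1 holds with some $t\prec1$, and then $X(\mathbf A_h)-n_h\prec1$.

Move the $k\prec1$ surplus particles to the deficient components $S_h$. Place them at distance at least $1/N$ from each other and from all the original points. Each has an available area of order one, and the energy changes by $O_\prec(1)$. Forgetting their labels and old positions costs a factor at most $(CN)^k$.

So the constraints hold with probability at least $e^{-O_\prec(1)}$. Apply Lemma A.1 again, with $t$ a larger power of $\log N$, and condition on the constraints. ∎

### A.2 Linear and bilinear estimates

Applying the definition of $\|\cdot\|_*$ twice gives, for $J\in C_c^4$,
$$
\Big|\iint J\,d\tau\,d\tau'\Big|\lesssim\|\tau\|_*\|\tau'\|_*\iint|D_z^2D_{z'}^2J|.\tag{A.1}
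$$
Let $P$ consist of one or two points, let $r_0\le r\le1$, and put $d=r+\operatorname{dist}(\cdot,P)$ and $s=|z-z'|$. A kernel is *admissible* if, for $i,j\le2$,
$$
|D_z^iD_{z'}^jJ|\prec\frac{\min(s,d(z))^{-i}\min(s,d(z'))^{-j}}{N\,d(z)\,d(z')}.
$$

**Lemma A.2.** *Let $\tau,\tau'$ be controlled.*

1. *If $|D^jf|\prec\operatorname{dist}(\cdot,P)^{-j}$ for $j\le2$, then $\tau(f\mathbf 1_{P^c})\prec1$.*
2. *If $J$ is admissible, then $\iint_{z\ne z'}J\,d\tau\,d\tau'\prec1$.*
3. *If $|D^j\varphi|\prec N^{-1}d^{-1-j}$ for $j\le4$, then $[\varphi]$ is admissible.*

*Proof.* For (1), cut off at distance $r_0$ from $P$. Use the local mass bound on the inner part and $\|\tau\|_*$ on the outer part.

For (2), cut off at $s\approx r_0$. The near part is $O_\prec(\int d^{-2})=O_\prec(1)$. For the far part, use (A.1) and separate $s\le d(z)/2$ from $s>d(z)/2$. This gives the bound
$$O_\prec\Big(\frac1{Nr_0^2}\int d^{-2}+\frac1N\Big(\int d^{-3}\Big)^2\Big)=O_\prec(1).$$

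For (3), use the mean value theorem when $s\le d(z)/2$. Otherwise $s\gtrsim\max(d(z),d(z'))$, and the bound follows by differentiating the quotient directly. ∎

## Appendix B. The free energy up to a power saving

Expansions of this type appear in [BBNY, AS]. We need one that is uniform in the background and allows singular boundaries, so we give a proof. In this appendix, $\prec$ refers to powers of $\log n$ and the mean spacing is of order one.

Call a background $\nu$ of integer mass $n$ *regular* if the following hold.

- $0\le\nu\le C_0$, and $\nu$ is supported in $B(0,C_0\sqrt n)$.
- There is a closed set $\Sigma$ whose $n^{1/4}$-neighborhood has area at most $C_0n^{7/8}$.
- On each component of $\Sigma^c$, either $\nu=0$, or $\nu\ge1/C_0$ and $|\nabla\nu|\le C_0n^{-1/2}$.

Let $Z^-(\nu)$ be the integral of $e^{-\beta F(X-\nu)}/n!$ over $(\operatorname{supp}\nu)^n$. Let $Z^+(\nu)$ be its integral over good configurations in $B(0,2C_0\sqrt n)$.

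**Proposition B.1.** *There are $c_\beta\in\mathbb R$ and $c_1>0$ such that, uniformly over regular $\nu$,*
$$
\log Z^-(\nu)\ge\mathcal F(\nu)-O(n^{1-c_1}),\qquad\log Z^+(\nu)\le\mathcal F(\nu)+O(n^{1-c_1}).
$$

Dilation by $\lambda$ adds $2\beta\kappa n\log\lambda$ to both sides. So the proposition also applies in the units of the main text, where regularity follows from (G1).

*Proof.* We use one elementary bound. For $m$ points and a bounded background $\nu'$ in a disk of radius at most $n$,
$$
F(X-\nu')\ge-C\big(m+(m-\nu'(\mathbb C))^2\big)\log n.\tag{B.1}
$$
To see this, spread the points on unit circles and use that $g+\log(2n+2)$ is a positive definite kernel on the enlarged disk.

**Step 1: cells.** Let $n^{1/100}\le L\le n^{1/20}$ and $w=L^{3/4}$. Let $\chi$ be the indicator of $[0,L]^2$ mollified at scale $w$, and let $Q$ be the $2w$-neighborhood of this square. For $m\approx L^2$, put
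$$
\mathsf z(L,m)=\frac1{m!}\int_{Q^m}e^{-\beta F(X-m\chi/L^2)}dX .
$$
By Lemma A.1, good configurations carry at least half of this integral. Moreover,
$$
\log\mathsf z(L,m)\prec L^2,\qquad\log\frac{\mathsf z(L,m+1)}{\mathsf z(L,m)}\prec1.\tag{B.2}
$$
The lower bounds follow from Jensen's inequality, with independent points of law $\chi/L^2$. The first upper bound follows from (B.1). The second holds because deleting one point and one unit of background from a good configuration changes $F$ by $O_\prec(1)$.

We shall show that $\log Z^-\ge\mathcal J-\mathcal E$ and $\log Z^+\le\mathcal J+\mathcal E$, where
$$
\mathcal J=L^{-2}\int_{\operatorname{supp}\nu\setminus\Sigma}\log\mathsf z(L,\lfloor L^2\nu\rfloor),\qquad\mathcal E=O_\prec(nL^{-1/4}).
$$
Call a translate $Q_c$ *inner* if it lies in $\operatorname{supp}\nu\setminus\Sigma$, and then put $m_c=\lfloor L^2\inf_{Q_c}\nu\rfloor$. For both grids below, (B.2) gives $\sum_{\rm inner}\log\mathsf z(L,m_c)=\mathcal J+O(\mathcal E)$.

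**Step 2: lower bound.** Use a grid of period $L+8w$. The leftover background $\nu_0=\nu-\sum_{\rm inner}m_c\chi_c/L^2$ is nonnegative, with mass $n_0\lesssim nL^{-1/4}$.

Put a good configuration of $m_c$ points in each inner cell. Add $n_0$ independent points of law $\nu_0/n_0$, and apply Jensen's inequality to them. Their mean interaction with the cells cancels that of $\nu_0$, and their mean energy is at most $Cn_0\log n$. Each configuration is counted at most $n^{n_0}$ times.

By (A.1) with cutoffs at scale $w$, two nearby cells interact by $O_\prec(L^4/w^4)=O_\prec(L)$. For two cells at distance $R\ge10L$, neutrality lets us subtract from $g(z-z')$ any function of $z$ alone or of $z'$ alone. Then (A.1) with cutoffs at scale $L$ gives $O_\prec(L^2/R^2)$. The total interaction is $O_\prec(n/L)$, which proves the lower bound.

**Step 3: upper bound.** We localize by averaging, in the spirit of [CLY]. Use the grid of period $L$, so that $\sum\chi_c=1$. Given a good $X$, assign each $z_i$ independently to the cell $c$ with probability $\chi_c(z_i)$. Let $X_c$ be the points assigned to $c$, and put $\sigma=X-\nu$, $\tau_c=X_c-\chi_c\nu$ and $q_c=\tau_c(1)$. Then
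$$
F(\sigma)-\mathbb E\sum_cF(\tau_c)=\frac12\iint_{z\ne z'}g(z-z')\,(1-A(z,z'))\,d\sigma\,d\sigma,\qquad A=\sum_c\chi_c(z)\chi_c(z').
$$

Write $s=|z-z'|$. The factor $1-A$ vanishes unless $z$ is within $s+w$ of the grid lines. So the part $s\lesssim1$ contributes $O_\prec(nw/L)$. To the rest we apply (A.1), which produces three kinds of terms.

- Terms with all derivatives on $g$ give $n\int_1^\infty s^{-3}\min(1,(s+w)/L)\,ds\lesssim nw/L$.
- Terms with $j\ge1$ derivatives on $A$ are supported in $s\lesssim L$. They give $O_\prec(nw^{-j}(1+L^{j-2}))=O_\prec(n/w)$.
- Terms involving the cutoff at scale $\sqrt n$ are smaller.

The difference is therefore $O(\mathcal E)$.

Let $\phi$ be $1$ or $g*\chi_c/L^2$. Then $\mathbb E\tau_c(\phi)=\sigma(\chi_c\phi)\prec L^2/w^2$. Only $O_\prec(Lw)$ points have $0<\chi_c<1$. Hence $\mathbb E\tau_c(\phi)^2\prec Lw$, and $q_c\prec Lw$ for every possible assignment.

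On an inner cell,
$$
\tilde\tau_c:=X_c-|X_c|\chi_c/L^2=\tau_c-q_c\chi_c/L^2+O(Ln^{-1/2})\chi_c ,
$$
so $\mathbb E|F(\tilde\tau_c)-F(\tau_c)|\prec Lw$. The other cells hold $O(\mathcal E)$ points in all, and we bound their energy from below by (B.1). Thus some assignment satisfies
$$\sum_{\rm inner}F(\tilde\tau_c)\le F(\sigma)+\mathcal E.$$
Sum over assignments and integrate. There are at most $(n+1)^{Cn/L^2}$ choices of the numbers $|X_c|$, and $|X_c|-m_c\prec Lw$ on inner cells. Now (B.2) gives the upper bound.

**Step 4: the limit.** Put $\gamma_L=L^{-2}\log\mathsf z(L,\lfloor L^2\rfloor)$. Apply Steps 2 and 3 to a cell background of side $L'$ and mass $m\approx L'^2$, dilated to have density one in its core. For $m^{1/100}\le L\le m^{1/20}$, this gives
$$
\frac1m\log\mathsf z(L',m)+\beta\kappa\log\frac m{L'^2}=\gamma_L+O(L^{-1/5}).\tag{B.3}
$$
In particular $\gamma_{L'}=\gamma_L+O(L^{-1/5})$ for $L^{11}\le L'\le L^{49}$. By iteration, $\gamma_L$ converges at rate $L^{-1/5}$ to a limit, which we call $-\beta c_\beta$. Substituting (B.3) into $\mathcal J$ gives $\mathcal J=\mathcal F(\nu)+O(n^{1-c_1})$. ∎

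*Proof of Lemma 2.1(2).* By (2.2), assume $\nu(S_h)=n_h$. Good configurations carry at least half of $Z_{\mathbf n}(\xi;\nu)$. On them $\sigma(\xi)\prec1$, and $\zeta\ge0$ everywhere. So $Z_{\mathbf n}(\xi;\nu)\le e^{O_\prec(1)}Z^+(\nu)$.

Conversely, the constraints cost a factor $e^{O_\prec(1)}$, as shown in Appendix A. Removing $\xi$ costs the same, by restricting to good configurations. Hence $Z_{\mathbf n}(\xi;\nu)\ge e^{-O_\prec(1)}Z^-(\nu)$, and Proposition B.1 concludes. ∎
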